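\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\um}{u_{\mathrm{mid}}}
\newcommand{\ul}{u_{\mathrm{low}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Cubic fractional KdV with non-localized data]{Global solutions of the
fractional Korteweg-de Vries equation with cubic nonlinearity for
non-localized data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $-1<\alpha<0$, the cubic fractional Korteweg-de Vries equation is
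shown to be globally well-posed for small data in $H^s$, $s>1-\alpha/2$, with no
assumption of spatial decay. The Sobolev norms stay bounded, and the mass has a
limiting distribution in frequency and in velocity. The uniform bounds fail if
the data are only small in the scaling critical space.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about real solutions of the modified fractional Korteweg-de Vries
equation
\begin{equation}\label{eq:main}
\partial_tu-|D|^\alpha\partial_xu=-u^2\partial_xu,\qquad -1<\alpha<0,
\end{equation}
on $\R_t\times\R_x$, with initial condition
\begin{equation}\label{eq:initial}
u(0,x)=u_0(x).
\end{equation}

The dispersive term has order less than one. The equation is therefore
quasilinear, and large data can form shocks \cite{KSW}. Saut and Wang \cite{SW}
proved that the solution is global when
\begin{equation}\label{SW}
\|u_0\|_{H^{100}}+\|\langle x\rangle u_0\|_{H^1}
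+\|(1+|\xi|)^{10}\widehat{u_0}\|_{L^\infty}
\end{equation}
is small. Their solution decays like $t^{-1/2}$, its $H^{100}$ norm is
$O(t^{p_0})$ for a small $p_0>0$, and it scatters after a logarithmic phase
correction. The weight is essential to their argument, since the decay rate is
what closes the energy estimates. For data of size $\eps$ in $H^s$, $s>3/2$, with
no weight, even the linear flow has no decay rate, and the energy method gives
only the lifespan $\eps^{-2}$.

We ask whether localization is needed at all. Ifrim and Tataru \cite{IT1}
conjectured that one-dimensional cubic \emph{defocusing} dispersive flows have
global dispersive solutions for all small Sobolev data. For $\alpha<0$, equation
\eqref{eq:main} is defocusing in their sense: the envelope $a$ of a wave of
frequency $\xi>0$ formally obeys, in a moving frame,
\[
\ii a_t+\tfrac12|\alpha|(1+\alpha)\xi^{\alpha-1}a_{xx}=\xi|a|^2a.
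\]

Our main result proves this conjecture for \eqref{eq:main} in the whole range of
$\alpha$. We write $\dot B^\sigma$ for the Besov space $\dot B^\sigma_{2,1}(\R)$.

\begin{theorem}\label{th:main}
Let $\alpha\in(-1,0)$ and $s>1-\frac\alpha2$. There are $\bar\eps,C>0$, depending
only on $\alpha$ and $s$, such that the following holds on the set
\begin{equation}\label{small}
\mathcal O=\big\{u_0\in H^s(\R):\
\|u_0\|_{\dot B^{-\alpha/2}}\|u_0\|_{\dot B^{1-\alpha/2}}<\bar\eps^2\big\},
\end{equation}
which contains a ball of $H^s$ centered at $0$.

\emph{(i)} Data in $\mathcal O\cap H^\infty$ have global solutions in
$C(\R;H^\infty)$. The solution map extends uniquely to a continuous map
$\mathcal O\to C(\R;H^s)$, for uniform convergence on bounded time intervals, and
its values solve \eqref{eq:main}-\eqref{eq:initial}. If $s>3/2$, the solution is
unique in $C(\R;H^s)$.

\emph{(ii)} For $0\le\sigma\le s$,
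\begin{equation}\label{bounds}
\sup_{t\in\R}\|u(t)\|_{\dot H^\sigma}\le C\|u_0\|_{\dot H^\sigma},\qquad
\|u\|_{L^6(\R\times\R)}\le C\|u_0\|_{L^2}^{2/3}.
\end{equation}

\emph{(iii)} As $t\to+\infty$, $\|u(t)\|_{L^\infty}\to0$. Moreover, there is a
positive measure $\mathfrak m$ on $\R\setminus\{0\}$, of mass $\|u_0\|_{L^2}^2$,
such that for all bounded continuous $\Phi$
\begin{align}
\int\Phi(\xi)|\widehat u(t,\xi)|^2\,\diff\xi
&\longrightarrow\int\Phi(\xi)\,\diff\mathfrak m(\xi),\label{as1}\\
\int\Phi(x/t)\,u(t,x)^2\,\diff x
&\longrightarrow\int\Phi\big(-(1+\alpha)|\xi|^\alpha\big)\,\diff\mathfrak m(\xi).
\label{as2}
\end{align}
\end{theorem}

Thus the last two norms in \eqref{SW} can be dropped, and the exponent $100$ can
be replaced by any $s>1-\alpha/2$, a threshold below the hyperbolic exponent
$3/2$. The Sobolev norms do not grow. When \eqref{SW} is small, both results
apply, so the factor $t^{p_0}$ can be removed from the $H^{100}$ bound of
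\cite{SW}. Part (iii) extends the amplitude part of modified scattering, in a weak
form, to data with no decay. We make no claim about the phase.

Condition \eqref{small} is invariant under the scaling
\begin{equation}\label{scaling}
u\longmapsto\ell^{\alpha/2}u(\ell^{1+\alpha}t,\ell x),
\end{equation}
whose critical Sobolev exponent is $s_c=(1-\alpha)/2$. For the equations of
\cite{IT4,IPT}, smallness in a critical space suffices. This is not so here,
because $s_c<\frac12-\alpha$:

\begin{theorem}\label{th:fail}
Let $\alpha\in(-1,0)$ and $0\le s_0<\frac12-\alpha$. For all $\eps,C>0$ there is
$u_0\in C_c^\infty(\R)$ with $\|u_0\|_{H^{s_0}}<\eps$ whose smooth solution either
does not exist on $[0,1]$ or satisfies
$\sup_{[0,1]}\|u(t)\|_{\dot H^2}>C\|u_0\|_{\dot H^2}$.
\end{theorem}

We use the classical local theory, which rests on the skew-adjointness of
$|D|^\alpha\partial_x$ (see \cite{Kato}). Data in $H^\infty$ have a unique maximal
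$H^\infty$ solution, which depends smoothly on parameters in the data and
continues as long as its $H^2$ norm is bounded. Theorem \ref{th:main} then comes
from a bootstrap on three families of frequency localized norms: $L^\infty L^2$,
$L^6$ and bilinear $L^2$. It is set up in Section \ref{s:boot} and closed in
Sections \ref{s:energy} and \ref{s:mor}. Rough data are reached through the
linearized equation in Section \ref{s:lin}.

Further results for localized data, on this and related equations, are in
\cite{SW2,ITwp,AA}. For non-localized data, the conjecture was proved for
semilinear and quasilinear Schr\"odinger flows in \cite{IT1,IT3}, and for a class of
semilinear flows with general dispersion in \cite{IT4}; see also \cite{IMT}. Its
higher dimensional version for gravity waves is proved in \cite{IPT}. None of
these results covers \eqref{eq:main}, which is quasilinear, is not of
Schr\"odinger type, has a symbol singular at the origin, and has no phase rotation
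symmetry. We know of no earlier global result for it without localization.

The general scheme is that of Ifrim and Tataru \cite{IT1,IT3,IT4}. It combines
frequency envelopes \cite{Tao}, quartic corrections of the densities in the spirit
of \cite{CKSTT1}, and interaction Morawetz functionals \cite{CKSTT2,PV}, and it
reads the defocusing sign from a symbol on the diagonal. Three points make it
work for \eqref{eq:main}. First, all four-wave resonances are trivial, so one
correction removes all balanced quartic terms. Second, the low frequency transport
speed may greatly exceed the group velocity, but it can be kept in the fluxes,
where it cancels at leading order. Third, the Morawetz weights can be chosen so
that the quartic terms are exact squares, averaged over translations. Related
translation averaged bounds and advected Morawetz functionals appear in
\cite{IPT}. Theorem \ref{th:fail} is proved by a small dispersion limit, as in
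\cite{CCT,Hur}.

We finish with the notation. The Fourier transform is unitary, $D=-\ii\partial_x$,
and
\[
\beta=-\alpha\in(0,1),\qquad \omega(\xi)=\xi|\xi|^{-\beta},\qquad
\delta(\xi,\eta)=\frac{\omega(\xi)-\omega(\eta)}{\xi-\eta}\quad(\xi\eta>0).
\]
So \eqref{eq:main} reads $\partial_tu=\ii\omega(D)u-\frac13\partial_x(u^3)$. If
$\xi_j>0$ and $\xi_1-\xi_2+\xi_3-\xi_4=0$, then
\begin{equation}\label{q}
\delta(\xi_1,\xi_2)-\delta(\xi_3,\xi_4)=(\xi_2-\xi_3)\,q(\xi),
\end{equation}
where $q$ is the smooth negative function on $(0,\infty)^4$ given by
\[
q=\int_0^1\!\!\int_0^1\omega''\big(ab\xi_1+(1-a)b\xi_2+(1-a)(1-b)\xi_3
+a(1-b)\xi_4\big)\,\diff a\,\diff b .
\]

Let $\theta=1.01$. The frequencies $\lambda,\mu,\nu$ range over $\theta^\Z$. Two of
them are \emph{separated}, written $\lambda\perp\mu$, if
$\max(\lambda/\mu,\mu/\lambda)\ge\theta^3$. Fix
$0\le\psi\in C_c^\infty(\theta^{-1},\theta)$ with $\sum_\lambda\psi(\xi/\lambda)=1$
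for $\xi>0$. For real $g$ put
\[
g_\lambda^+=\psi(D/\lambda)g,\qquad g_\lambda^-=\overline{g_\lambda^+},\qquad
g_\lambda=g_\lambda^++g_\lambda^-,\qquad
\|g\|_{\dot B^\sigma}=\sum_\lambda\lambda^\sigma\|g_\lambda^+\|_{L^2}.
\]
Fix also a smooth $\chi\ge0$, equal to $1$ on $[\theta^{-3},\theta^3]$ and supported
in $[\theta^{-4},\theta^4]$, and let $\phi=\chi^3$. The multiplier $\Pi_\lambda$ has a
smooth even symbol, a function of $\xi/\lambda$, equal to $1$ for
$|\xi|\le\lambda/100$ and to $0$ for $|\xi|\ge\lambda/50$. Norms of functions of
$(t,x)$ are taken on $J\times\R$, where $J$ is the time interval at hand. Unless
stated otherwise, implicit constants depend only on $\alpha$ and $s$.

\section{Pointwise estimates and a priori bounds}\label{s:boot}

Fix an even function $w\sim\langle x\rangle^{-2}$ with $\int w=1$ and $\widehat w$
supported in $[-\frac1{100},\frac1{100}]$. One obtains it by convolving
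$\langle x\rangle^{-2}$ with a nonnegative band-limited Schwartz function. Let
$w_\lambda(x)=\lambda w(\lambda x)$. Comparison with the Poisson kernel gives
$w_\lambda*w_\mu\lesssim w_\mu$ for $\mu\lesssim\lambda$. We define the
\emph{amplitudes} of $u$ by
\[
U_\lambda=\big(w_\lambda*|u_\lambda^+|^2\big)^{1/2}.
\]
The function $u_\lambda^+$ is reproduced by a Schwartz kernel at scale
$\lambda^{-1}$. Hence the Cauchy-Schwarz and Young inequalities give
\begin{align}
&|u_\lambda^+(x+h)|+\lambda^{-1}|\partial_xu_\lambda^+(x+h)|+U_\lambda(x+h)
\lesssim\langle\lambda h\rangle U_\lambda(x),\label{p1}\\
&w_\lambda*(U_\mu U_\nu)\lesssim U_\mu U_\nu\qquad(\mu,\nu\lesssim\lambda),\label{p2}\\
&\|U_\lambda\|_{L^p_x}+\lambda^{-1/p}\|U_\lambda\|_{L^\infty_x}
\lesssim\|u_\lambda^+\|_{L^p_x}\qquad(p\ge2).\label{p3}
\end{align}

Multilinear forms are normalized so that the symbol $1$ gives the product. A form
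with symbol $t(\xi/\lambda)$, where $t$ is smooth and supported in a fixed ball,
can be written as
\begin{equation}\label{kernel}
\int K(h)\prod_jg_j(x+h_j/\lambda)\,\diff h
\end{equation}
with a Schwartz kernel $K$. By \eqref{p1}, its value on pieces $u_{\nu_j}$ with
$\nu_j\lesssim\lambda$ is pointwise $O(\prod U_{\nu_j})$. If one argument is instead
an arbitrary function $g$, its $L^1_x$ norm is $O(\int|g|\prod U_{\nu_j})$. We use
these facts without further comment.

Given $\lambda$, let $\cI_\lambda=[\lambda/100,100\lambda]$ and
\begin{gather*}
\um=\sum_{\nu\in\cI_\lambda}u_\nu,\qquad
\ul=\sum_{\nu<\lambda/1000}u_\nu,\qquad V_\lambda=\ul^2,\\
N_\lambda=\sum_{\nu\in\cI_\lambda}U_\nu,\qquad
G_\lambda=\sum_{\nu,\nu'<\lambda/1000}\nu\,U_\nu U_{\nu'}.
\end{gather*}
Here $V_\lambda$ is the transport speed felt at frequency $\lambda$. From
\eqref{p1}, \eqref{p2}, and factoring $V_\lambda-V_\mu$ as a difference of squares,
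\begin{equation}\label{VG}
|\partial_xV_\lambda|+w_\lambda*G_\lambda\lesssim G_\lambda,\qquad
G_\mu+\mu|V_\lambda-V_\mu|\lesssim G_\lambda\quad(\mu\le\lambda).
\end{equation}
Finally, with $v=\phi(D/\lambda)u$, we set
\[
E_\lambda(x,y)=(\partial_x+\partial_y)\big(v(x)\overline{v(y)}\big),\qquad
\cD_\lambda^2=\int_J\iint w_\lambda(x-y)|E_\lambda|^2\,\diff x\,\diff y\,\diff t .
\]

Fix an integer $n_0>\max(s,2)$ and define the frequency envelope of $u_0$ by
\[
c_\lambda=\sum_\nu\min\{\lambda/\nu,(\nu/\lambda)^{n_0}\}\|(u_0)_\nu^+\|_{L^2}.
\]
Then $\|(u_0)_\lambda^+\|_{L^2}\le c_\lambda$ and
\begin{equation}\label{slow}
(\lambda/\nu)^{n_0}c_\lambda\le c_\nu\le(\nu/\lambda)c_\lambda\qquad(\lambda\le\nu).
\end{equation}
By Young's inequality, for $0\le\sigma\le\max(s,2)$,
\begin{equation}\label{young}
\|\lambda^\sigma c_\lambda\|_{\ell^1}\lesssim\|u_0\|_{\dot B^\sigma},\qquad
\|\lambda^\sigma c_\lambda\|_{\ell^2}\lesssim\|u_0\|_{\dot H^\sigma}.
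\end{equation}
After rescaling (see Section \ref{s:end}), condition \eqref{small} becomes
\begin{equation}\label{eps}
\sum_\lambda\lambda^\sigma c_\lambda\le\eps\qquad\text{for all }\
\tfrac\beta2\le\sigma\le1+\tfrac\beta2 .
\end{equation}
Note that this range contains $\frac12$, $\frac{1+\beta}2$ and $1$. The bounds to be
propagated are
\begin{align}
\|u_\lambda^+\|_{L^\infty L^2}&\le2c_\lambda,\label{B1}\\
\|u_\lambda^+\|_{L^6}^6+\lambda^{-2-\beta}\cD_\lambda^2&\le Ac_\lambda^4,\label{B2}\\
\|U_\lambda U_\mu\|_{L^2}^2&\le A\min(\lambda,\mu)^\beta c_\lambda^2c_\mu^2
\qquad(\lambda\perp\mu).\label{B3}
\end{align}

\begin{theorem}\label{th:env}
There is $A_0=A_0(\alpha,s)$ such that, if $\eps$ is small enough and
$u_0\in H^\infty$ satisfies \eqref{eps}, the solution is global and obeys
\eqref{B1}-\eqref{B3} on $J=\R$ with $A=A_0$.
\end{theorem}

By the symmetry $u(t,x)\mapsto u(-t,-x)$ we consider only $J=[0,T]$, and we may
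assume $u_0\ne0$. The best constants in \eqref{B1}-\eqref{B3} are continuous in $T$.
Indeed, with $C$ depending on $u$ and on a compact interval of existence, we have
$c_\lambda\ge C^{-1}\min(\lambda,\lambda^{-n_0})$, and $\|u_\lambda^+(t)\|_{L^2}$ has
Lipschitz constant $C\lambda\langle\lambda\rangle^{-n_0-3}$. So the ratios
$\|u_\lambda^+(t)\|_{L^2}/c_\lambda$ are uniformly Lipschitz and
$O(\langle\lambda\rangle^{-2})$. By Bernstein's inequality, the time integrands in
\eqref{B2} and \eqref{B3}, divided by the right-hand sides, are then bounded
uniformly in $\lambda,\mu$.

It is therefore enough to \emph{assume \eqref{B1}-\eqref{B3} with $A=\eps^{-1}$, and
to recover them with $3/2$ in place of $2$ and with $A\lesssim1$}. The solution is
then global, since \eqref{B1} and \eqref{young} bound its $H^2$ norm. The next two
sections carry out this improvement. We record that \eqref{eps}-\eqref{B3} imply
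\begin{equation}\label{N}
\|N_\lambda\|_{L^\infty L^2}\lesssim c_\lambda,\qquad
\|N_\lambda\|_{L^\infty}^2\lesssim\lambda c_\lambda^2\le\eps^2\lambda^{-\beta},\qquad
\|G_\lambda N_\lambda^2\|_{L^1}\lesssim A\eps^2c_\lambda^2 .
\end{equation}
For the last bound, apply \eqref{B3} to $N_\lambda U_\nu$ and to $N_\lambda U_{\nu'}$.

\section{Estimates on $\|u_\lambda^+\|_{L^\infty L^2}$}\label{s:energy}

Let $\cS$ be the space of smooth symmetric complex functions $m(\xi,\eta)$
supported in $\{\xi\eta<0,\ \frac34\le|\xi|,|\eta|\le\frac43\}$, and put
$\tilde m(\xi)=m(\xi,-\xi)$. Given $m\in\cS$ and $\lambda$, let $\cM$ be the bilinear
form with symbol $m_\lambda=m(\cdot/\lambda)$. The \emph{density} of a real function
$g$ is $M=\cM(g,g)$. Its \emph{flux} $P$ is the quadratic form in $g$ with symbol
$-\delta(\xi,-\eta)m_\lambda(\xi,\eta)$. In this section implicit constants contain
a factor $\|m\|_{C^k}$, for a fixed large $k$.

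If $\partial_tg=\ii\omega(D)g-\partial_x(V_\lambda g+h)$, then
\begin{equation}\label{basic}
\partial_tM+\partial_x(P+V_\lambda M)=\mathcal C(g)-2\cM(g,\partial_xh),
\end{equation}
where $\mathcal C(g)=\partial_x(V_\lambda M)-2\cM(g,\partial_x(V_\lambda g))$. As a
trilinear form in $(g,g,V_\lambda)$, this commutator has symbol
\[
\ii\big[(\xi+\eta+\zeta)m_\lambda(\xi,\eta)-(\eta+\zeta)m_\lambda(\xi,\eta+\zeta)
-(\xi+\zeta)m_\lambda(\xi+\zeta,\eta)\big].
\]
It vanishes at $\zeta=0$, and for $|\zeta|\le\lambda/100$ it is supported in
$\lambda/2\le|\xi|,|\eta|\le2\lambda$. So $\mathcal C(g)$ is a form of type
\eqref{kernel} in $(g,g,\partial_xV_\lambda)$, and
\begin{equation}\label{comm}
|\mathcal C(g)|\lesssim G_\lambda N_\lambda[g]^2,
\end{equation}
where $N_\lambda[g]$ is defined like $N_\lambda$, with $g$ in place of $u$.

\begin{proposition}\label{pr:law}
Let $u\in C(J;H^s)$ solve \eqref{eq:main} and satisfy \eqref{eps}-\eqref{B3}. Let
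$M,P$ be its density and flux for some $m\in\cS$. There are quadrilinear forms
$B,F$ in $\um$, with symbols $\lambda^\beta b(\xi/\lambda)$ and $f(\xi/\lambda)$ depending
linearly on $m$, such that $M^\sharp=M+B$ obeys
\begin{equation}\label{law}
\partial_tM^\sharp+\partial_x(P+F+V_\lambda M^\sharp)=R,
\end{equation}
and the following hold.

\emph{(a)} $b$ and $f$ have a fixed compact support,
$\|b\|_{C^l}+\|f\|_{C^l}\le C_l\|m\|_{C^{l+3}}$ for all $l$, and
\begin{equation}\label{sizes}
|M|+\lambda^\beta|P|+|M^\sharp|\lesssim N_\lambda^2,\qquad
\lambda^{-\beta}|B|+|F|\lesssim N_\lambda^4 .
\end{equation}

\emph{(b)} $\|\Pi_\lambda R(t)\|_{L^1_x}\lesssim\mathcal R_\lambda(t)$, where
$\mathcal R_\lambda$ does not depend on $m$ and
$\int_J\mathcal R_\lambda\le A\eps^2c_\lambda^2$.

\emph{(c)} For $\frac12\le\xi\le2$, at every permutation of $(\xi,\xi,-\xi,-\xi)$,
\begin{equation}\label{diag}
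f+\omega'(\xi)b=\tfrac16\big(3\tilde m(\xi)+\xi\tilde m'(\xi)\big).
\end{equation}
\end{proposition}

\begin{proof}
Write $u^3=3V_\lambda u-2\ul^3+\um^3+\Upsilon$. Here $\Upsilon$ is the sum of the
products $u_{\nu_1}u_{\nu_2}u_{\nu_3}$ in which at least two frequencies are
$\ge\lambda/1000$ and not all three lie in $\cI_\lambda$. Since $\cM(u,\partial_x\ul^3)=0$,
\eqref{basic} gives
\begin{equation}\label{uncorr}
\partial_tM+\partial_x(P+V_\lambda M)=\mathcal C(u)-\tfrac23\cM(u,\partial_x\Upsilon)
-\tfrac23\cM(\um,\partial_x\um^3).
\end{equation}
The term $\mathcal C(u)$ satisfies (b) by \eqref{comm} and \eqref{N}.

\medskip\noindent{\bf Step 1: the unbalanced terms.}
Consider a nonzero term
$\Pi_\lambda\cM(u_{\nu_0},\partial_x(u_{\nu_1}u_{\nu_2}u_{\nu_3}))$ coming from $\Upsilon$,
with $\nu_1\ge\nu_2\ge\nu_3$. Then $\nu_0\sim\lambda$ and $\nu_1\sim\nu_2\gtrsim\lambda$.
By Lemma \ref{le:sep} and \eqref{B3}, its $L^1$ norm is at most a constant times
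\[
\lambda\|U_{\nu_0}U_{\nu_1}U_{\nu_2}U_{\nu_3}\|_{L^1}
\lesssim A\lambda(\lambda\nu_3)^{\beta/2}c_\lambda c_{\nu_1}^2c_{\nu_3}
\lesssim Ac_\lambda^2\,(\nu_1^{1+\beta/2}c_{\nu_1})(\nu_3^{\beta/2}c_{\nu_3}).
\]
We used $\lambda c_{\nu_1}\lesssim\nu_1c_\lambda$, from \eqref{slow}. By \eqref{eps} the
sum is $O(A\eps^2c_\lambda^2)$.

\medskip\noindent{\bf Step 2: the balanced term.}
Let $\Sigma=\sum_1^4\xi_j$ and $\Omega=\sum_1^4\omega(\xi_j)$. The last term of
\eqref{uncorr} has the symmetric symbol $\lambda n(\xi/\lambda)$, where
\[
n=-\frac\ii6\sum_{j=1}^4(\Sigma-\xi_j)\,m(\xi_j,\Sigma-\xi_j).
\]
On $\Sigma=0$ this equals $\frac\ii6\sum\xi_j\tilde m(\xi_j)$. As $\tilde m$ is even, $n$
vanishes when $\xi_1+\xi_2=\xi_3+\xi_4=0$. Lemma \ref{le:div} provides $b,f$ with
\begin{equation}\label{division}
n+\ii\Omega b+\ii\Sigma f=0\qquad\text{for }\ \tfrac1{200}\le|\xi_j|\le200 .
\end{equation}
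This gives (a), since $|B|\lesssim\eps^2N_\lambda^2$ by \eqref{N}. At
$(\xi,\xi,-\xi,-\xi)$ we have $\Sigma=\Omega=0$ and, by the symmetry of $m$,
\[
\partial_{\xi_1}n=-\tfrac\ii6\big(3\tilde m(\xi)+\xi(\partial_1m-\partial_2m)(\xi,-\xi)\big)
=-\tfrac\ii6(3\tilde m+\xi\tilde m').
\]
Differentiating \eqref{division} in $\xi_1$ proves (c).

\medskip\noindent{\bf Step 3: the sextic terms.}
By \eqref{division}, the quartic part of $\partial_tB+\partial_xF$ cancels the last
term of \eqref{uncorr}. What remains of $R$ is
\[
R_6=\partial_x(V_\lambda B)
-\tfrac43B\big(\um,\um,\um,\partial_x(u^3-\ul^3)_{\mathrm{mid}}\big),
\]
where we used $(\ul^3)_{\mathrm{mid}}=0$. Let $\tilde N$, $H$ and $\Xi$ be the sums of
$U_\nu$ over $\nu\in[\lambda/1000,1000\lambda]$, over the complement of this interval, and
over $\nu\ge\lambda/1000$, respectively. Then
\[
|u^3-\ul^3|\lesssim\Xi(\tilde N^2+H^2)\lesssim\tilde N^3+\Xi H^2,\qquad
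|\partial_x(V_\lambda B)|\lesssim\lambda^{1+\beta}N_\lambda^4H^2 .
\]
By \eqref{eps}-\eqref{B3}, $\|\Xi\|_{L^\infty}\lesssim\eps\lambda^{-(1+\beta)/2}$ and
$\|N_\lambda H\|_{L^2}^2\lesssim A\eps^2c_\lambda^2$. Since $N_\lambda\le\Xi$,
\[
\|R_6\|_{L^1}\lesssim\lambda^{1+\beta}\big(\|\tilde N\|_{L^6}^6
+\|\Xi\|_{L^\infty}^2\|N_\lambda H\|_{L^2}^2\big)\lesssim A\eps^2c_\lambda^2 .
\]
In all three steps the bound at a fixed time is an integral of amplitudes that
does not involve $m$. This proves (b).
\end{proof}

Now take $m=\frac12\psi(|\xi|)\psi(|\eta|)\mathbf 1_{\xi\eta<0}$, so that
$M=|u_\lambda^+|^2$, and integrate \eqref{law} in $x$ and $t$. We have
$\int R\,\diff x=\int\Pi_\lambda R\,\diff x$, $\|B\|_{L^\infty L^1}\lesssim\eps^2c_\lambda^2$ and
$A=\eps^{-1}$. Therefore
\[
\|u_\lambda^+\|_{L^\infty L^2}^2\le(1+C\eps)c_\lambda^2,
\]
which improves \eqref{B1}.

\section{Estimates on $\|u_\lambda^+\|_{L^6}$ and $\|U_\lambda U_\mu\|_{L^2}$}\label{s:mor}

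In this section we complete the proof of Theorem \ref{th:env} by showing:

\begin{theorem}\label{th:mor}
Let $u$ be an $H^\infty$ solution satisfying \eqref{eps}-\eqref{B3} with
$A=\eps^{-1}$. Then \eqref{B2} and \eqref{B3} hold with $A\lesssim1$.
\end{theorem}

\subsection{An interaction inequality}
We use the symmetric pairing
\[
\langle g,h\rangle_\mu=\int_J\iint w_\mu(x-y)g(t,x)h(t,y)\,\diff x\,\diff y\,\diff t .
\]
For smooth functions $\rho,Q$ that are integrable in $x$, together with their
derivatives, define
\[
[\rho,Q]_\lambda=\|\rho\|_{L^\infty L^1}+\lambda^{-1}\|\rho\|_{L^\infty}
+\|G_\lambda\rho\|_{L^1}
+\big\|\Pi_\lambda\big(\partial_t\rho+\partial_x(Q+V_\lambda\rho)\big)\big\|_{L^1}.
\]
Proposition \ref{pr:law} and \eqref{N} give
\begin{equation}\label{lawsize}
[M^\sharp,P+F]_\lambda\lesssim\|m\|_{C^k}c_\lambda^2 .
\end{equation}

\begin{lemma}\label{le:int}
If $\mu\le\lambda$, then
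$|\langle Q,\rho^*\rangle_\mu-\langle\rho,Q^*\rangle_\mu|
\lesssim[\rho,Q]_\lambda[\rho^*,Q^*]_\mu$.
\end{lemma}

\begin{proof}
Let $R=\partial_t\rho+\partial_x(Q+V_\lambda\rho)$, and define $R^*$ likewise with
$V_\mu$. Let $\Gamma(x)=\int_0^xw_\mu$ and
$I(t)=\iint\Gamma(x-y)\rho(x)\rho^*(y)\,\diff x\,\diff y$. Then
\begin{align*}
I'={}&\iint w_\mu(x-y)\big(Q(x)\rho^*(y)-\rho(x)Q^*(y)\big)
+\iint\Gamma(x-y)\big(R(x)\rho^*(y)+\rho(x)R^*(y)\big)\\
&+\iint w_\mu(x-y)\big(V_\lambda(x)-V_\mu(y)\big)\rho(x)\rho^*(y).
\end{align*}
We have $|\Gamma|\le\frac12$ and $\Pi_\lambda\Gamma=\Pi_\mu\Gamma=\Gamma$, because $\Gamma$ is odd and
$\Gamma'$ is band-limited. So $I$ and the time integral of the second term obey the
required bound. For the last term, \eqref{VG} gives
$|V_\lambda(x)-V_\mu(x)|\lesssim\mu^{-1}G_\lambda(x)$. Since $w$ is comparable to a
decreasing function of $|x|$, it also gives
\[
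w_\mu(x-y)|V_\mu(x)-V_\mu(y)|
\lesssim\int w_\mu(x-z)|\partial_xV_\mu(z)|\,\diff z\lesssim G_\lambda(x).
\]
Hence the last term contributes
$O\big(\|G_\lambda\rho\|_{L^1}(\mu^{-1}\|\rho^*\|_{L^\infty}+\|\rho^*\|_{L^\infty L^1})\big)$.
\end{proof}

We apply the lemma to sums of products of densities. Let $r(\xi_1,\dots,\xi_4)$ be
smooth and supported in $[\theta^{-4},\theta^4]^4$, with uniformly bounded
derivatives. A Fourier series expansion gives
\[
r=\sum_jr_j(\xi_1,\xi_2)\,r_j^*(\xi_3,\xi_4),\qquad
\sum_j\|r_j\|_{C^l}\|r_j^*\|_{C^l}\le C_l\quad\text{for all }l,
\]
with factors supported in $[\frac34,\frac43]^2$. Define $m_j\in\cS$ by
$m_j(\xi,\eta)=\frac12r_j(\xi,-\eta)$ for $\xi>0>\eta$, and define $m_j^*$ likewise. Let
$M_j,P_j$ be the density and flux of a real function $g$ at frequency $\lambda$. Let
$M_j^*,P_j^*$ be those of a real function $h$ at frequency $\mu$. Then
\[
\mathcal J_4=\sum_j\big(\langle P_j,M_j^*\rangle_\mu-\langle M_j,P_j^*\rangle_\mu\big)
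\]
is the integral against $w_\mu(x-y)$ of a quadrilinear form in
$g^+(x),\overline{g^+(x)},h^+(y),\overline{h^+(y)}$, where $g^+,h^+$ are the positive
frequency parts. At the frequencies $\lambda\xi_1,\lambda\xi_2,\mu\xi_3,\mu\xi_4$ its symbol
is
\begin{equation}\label{J4}
r(\xi)\big(\mu^{-\beta}\delta(\xi_3,\xi_4)-\lambda^{-\beta}\delta(\xi_1,\xi_2)\big).
\end{equation}
When $g=h=u$, Lemma \ref{le:int} and \eqref{lawsize} give
\begin{equation}\label{master}
\Big|\sum_j\big(\langle P_j+F_j,M_j^*+B_j^*\rangle_\mu
-\langle M_j+B_j,P_j^*+F_j^*\rangle_\mu\big)\Big|\lesssim c_\lambda^2c_\mu^2 .
\end{equation}
We split this sum by degree as $\mathcal J_4+\mathcal J_6+\mathcal J_8$.

\subsection{Proof of Theorem \ref{th:mor}: the bound \eqref{B2}}
Take $\mu=\lambda$, $g=h=u$ and
\[
r=\frac{\xi_1-\xi_4}{|q(\xi)|}\prod_{l=1}^4\phi(\xi_l).
\]

\noindent{\bf Step 1: the terms of degree four and eight.}
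After integration in $x$ and $y$, only the set $\xi_1-\xi_2+\xi_3-\xi_4=0$ matters.
There, by \eqref{q}, the symbol \eqref{J4} equals
$\lambda^{-\beta}(\xi_1-\xi_4)(\xi_2-\xi_3)\prod\phi(\xi_l)$. This is the symbol of
$\lambda^{-2-\beta}|E_\lambda|^2$. So
\[
\mathcal J_4=\lambda^{-2-\beta}\cD_\lambda^2 .
\]
By \eqref{sizes} and \eqref{N},
$|\mathcal J_8|\lesssim\lambda^\beta\|N_\lambda\|_{L^\infty}^2\|N_\lambda\|_{L^6}^6
\lesssim A\eps^2c_\lambda^4\le c_\lambda^4$.

\medskip\noindent{\bf Step 2: the main term of degree six.}
For a symbol $t(\xi_1,\dots,\xi_6)$, consider the form in $\um$ with symbol
$t(\xi/\lambda)$, whose first four inputs are placed at $x$ and last two at $y$. Let
$\mathcal T[t]$ be its integral in $t,x,y$ against $w_\lambda(x-y)$. Since the pairing is
symmetric, $\mathcal J_6=\mathcal T[t]$ with
\[
t=\sum_j\big((f_j+\delta b_j)\,m_j^*-(f_j^*+\delta b_j^*)\,m_j\big).
\]
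Here $f_j,b_j,f_j^*,b_j^*$ depend on $\xi_1,\dots,\xi_4$, the symbols $m_j,m_j^*$ depend on
$\xi_5,\xi_6$, and $\delta=\delta(\xi_5,-\xi_6)$. Let
\[
\Delta=\{|\xi_1|=\dots=|\xi_6|,\ \ \xi_1+\dots+\xi_4=\xi_5+\xi_6=0\}.
\]
At a point of $\Delta$ with common modulus $\xi$, we have $\delta=\omega'(\xi)$ and
$\tilde m_j(\xi)=\frac12r_j(\xi,\xi)$. So \eqref{diag} gives
\[
t=\frac\xi6\sum_j\big(\tilde m_j'\,\tilde m_j^*-\tilde m_j\,(\tilde m_j^*)'\big)
=\frac\xi{24}(\partial_\xi-\partial_\eta)\,r(\xi,\xi,\eta,\eta)\Big|_{\eta=\xi}
=\frac{\xi\,\phi(\xi)^4}{12|\omega''(\xi)|}.
\]
The positivity of this expression is the defocusing property. It equals
$\Theta(\xi)^6$ for the smooth function $\Theta=\chi^2\,(\xi/(12|\omega''|))^{1/6}$. Put
\[
t_0=t-\prod_{l=1}^6\Theta(|\xi_l|),\qquad\tilde u=\Theta(|D|/\lambda)u .
\]
The function $\tilde u$ is real, and $\tilde u^2\lesssim w_\lambda*\tilde u^2$ as in
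\eqref{p1}. Since $\Theta>0$ on the support of $\psi$,
\[
\mathcal T[t-t_0]=\langle\tilde u^4,\tilde u^2\rangle_\lambda
\gtrsim\|\tilde u\|_{L^6}^6\gtrsim\|u_\lambda^+\|_{L^6}^6 .
\]

\noindent{\bf Step 3: the remainder.}
The symbol $t_0$ vanishes on $\Delta$, and it vanishes unless
$\frac34\le|\xi_5|\le\frac43$. Expand the six inputs of $\mathcal T[t_0]$ into the finitely
many pieces $u_{\nu_l}^\pm$, $\nu_l\in\cI_\lambda$.

Suppose first that two of the $\nu_l$ are separated. By \eqref{p2}, the term is
$O(\|\prod U_{\nu_l}\|_{L^1})$. Apply \eqref{B3} to the separated pair, and place three
other factors in $L^6$ and the last one in $L^\infty$. This gives the bound
\begin{equation}\label{rem}
A^{1/2}\lambda^{\beta/2}c_\lambda^2\cdot A^{1/2}c_\lambda^2\cdot\lambda^{1/2}c_\lambda
\le A\eps c_\lambda^4=c_\lambda^4 .
\end{equation}

Otherwise all $\nu_l$ lie in an interval $[\nu,\theta^2\nu]$, and we may assume
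$\nu\ge\lambda/2$. The support of $\widehat w$ forces
$|\xi_1+\dots+\xi_4|,\,|\xi_5+\xi_6|\le\frac1{100}$. So the signs are balanced among the
first four inputs and among the last two. In such an orthant, $t_0$ vanishes
whenever all $|\xi_l|$ are equal. By Taylor's formula, it is a sum of smooth
multiples of the factors $\xi_i+\xi_k$ with $\xi_i>0>\xi_k$. Also
$\phi(\cdot/\nu)=1$ on the support of each $\psi(\cdot/\nu_l)$. Thus our term is a
finite sum of expressions
\[
\lambda^{-1}\int_J\iiint K(h)\,w_\lambda(x-y)\,
E_\nu\Big(x_i+\frac{h_i}\lambda,x_k+\frac{h_k}\lambda\Big)
\prod_{l\ne i,k}u_{\nu_l}^\pm\Big(x_l+\frac{h_l}\lambda\Big)
\,\diff h\,\diff x\,\diff y\,\diff t,
\]
with $K$ Schwartz, $x_l=x$ for $l\le4$, and $x_l=y$ for $l\ge5$. Apply the
Cauchy-Schwarz inequality for the measure $|K(h)|w_\lambda(x-y)$. Under this measure,
the difference of the two arguments of $E_\nu$ has a density $O(w_\nu)$. So the
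factor $E_\nu$ contributes $O(\cD_\nu)$, and
$\lambda^{-1}\cD_\nu\lesssim A^{1/2}\lambda^{\beta/2}c_\lambda^2$. The other four factors are
estimated in $L^6$ and $L^\infty$ as before. We obtain \eqref{rem} again.

Inserting Steps 1-3 into \eqref{master}, we conclude that
\begin{equation}\label{L6}
\lambda^{-2-\beta}\cD_\lambda^2+\|u_\lambda^+\|_{L^6}^6\lesssim c_\lambda^4 .
\end{equation}

\subsection{Proof of Theorem \ref{th:mor}: the bound \eqref{B3}}
Let $\mu\le\theta^{-3}\lambda$ and take
\begin{equation}\label{rsep}
r=\frac{\prod_{l=1}^4\psi(\xi_l)}
{\delta(\xi_3,\xi_4)-(\mu/\lambda)^\beta\delta(\xi_1,\xi_2)} .
\end{equation}
On the support of the numerator, the denominator is at least
$(1-\beta)(\theta^{-\beta}-\theta^{-2\beta})>0$. So $r$ is smooth, uniformly in
$\lambda,\mu$. By \eqref{J4}, for any real $g$ and $h$,
\begin{equation}\label{J4sep}
\mathcal J_4=\mu^{-\beta}\big\langle|g_\lambda^+|^2,|h_\mu^+|^2\big\rangle_\mu
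\gtrsim\mu^{-\beta}\int_J\int\big(w_\lambda*|g_\lambda^+|^2\big)
\big(w_\mu*|h_\mu^+|^2\big),
\end{equation}
where we used $w_\lambda*w_\mu\lesssim w_\mu$. For $g=h=u$, the right-hand side is
$\mu^{-\beta}\|U_\lambda U_\mu\|_{L^2}^2$. By \eqref{sizes},
\[
|\mathcal J_6+\mathcal J_8|\lesssim(\lambda/\mu)^\beta\langle N_\lambda^4,N_\mu^2\rangle_\mu
+\langle N_\lambda^2,N_\mu^4\rangle_\mu .
\]

If $\lambda\le10^5\mu$, this is $O(c_\lambda^2c_\mu^2)$ by H\"older's inequality and the
improved bound \eqref{L6}. If $\lambda>10^5\mu$, every frequency in $\cI_\lambda$ is
separated from every frequency in $\cI_\mu$. Then \eqref{N}, \eqref{p2} and
\eqref{B3} give the bound
\[
\eps^2\mu^{-\beta}\|N_\lambda N_\mu\|_{L^2}^2\lesssim A\eps^2c_\lambda^2c_\mu^2
\le c_\lambda^2c_\mu^2 .
\]
In both cases \eqref{master} yields
$\|U_\lambda U_\mu\|_{L^2}^2\lesssim\mu^\beta c_\lambda^2c_\mu^2$. This proves Theorem
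\ref{th:mor}, and with it Theorem \ref{th:env}. \qed

\section{Estimates on the linearized equation}\label{s:lin}

\begin{theorem}\label{th:lin}
Let $u$ be as in Theorem \ref{th:env}, with $\eps$ small. If $z\in C(\R;H^\infty)$ is a
real solution of $\partial_tz=\ii\omega(D)z-\partial_x(u^2z)$, then
$\|z(t)\|_{L^2}\le Ce^{C|t|}\|z(0)\|_{L^2}$, with $C=C(\alpha,s)$.
\end{theorem}

\begin{proof}
It suffices to prove $\|z\|_{L^\infty L^2}\lesssim\|z(t_0)\|_{L^2}$ on every interval
$J\ni t_0$ of length one. On such an interval, \eqref{p3}, \eqref{B2} and
\eqref{eps} give
\begin{equation}\label{L2Linf}
\lambda\|N_\lambda\|_{L^2L^\infty}^2\lesssim\lambda^{4/3}\sum_{\nu\in\cI_\lambda}
\|u_\nu^+\|_{L^6}^2\lesssim(\lambda c_\lambda)^{4/3}\le\eps .
\end{equation}
So the last term of \eqref{uncorr} is $O(\eps c_\lambda^2)$ in $L^1$, and no correction
is needed. The densities of $u$ satisfy
\begin{equation}\label{ulaw}
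[M,P]_\lambda\lesssim\|m\|_{C^k}c_\lambda^2 .
\end{equation}

Assume $z(t_0)\ne0$. Let $Z_\lambda$ be the amplitudes of $z$, and let
\[
e_\lambda=\sum_\nu\min(\lambda/\nu,\nu/\lambda)^{\beta/4}\|z_\nu^+(t_0)\|_{L^2}.
\]
Let $X$ be the least number such that, for all $\lambda$ and all $\mu\perp\lambda$,
\begin{gather*}
\|z_\lambda^+\|_{L^\infty L^2}\le Xe_\lambda,\qquad
\|Z_\lambda U_\mu\|_{L^2}\le X\min(\lambda,\mu)^{\beta/2}e_\lambda c_\mu,\\
\|Z_\lambda Z_\mu\|_{L^2}\le X^2\min(\lambda,\mu)^{\beta/2}e_\lambda e_\mu .
\end{gather*}
It is finite by \eqref{p3}, because
$\langle\lambda\rangle\|z_\lambda^+\|_{L^\infty L^2}/e_\lambda$ is bounded, as in Section
\ref{s:boot}.

Apply \eqref{basic} with $g=z$ and $h=(u^2-V_\lambda)z$. As in \eqref{N}, we have
$\|G_\lambda N_\lambda[z]^2\|_{L^1}\lesssim\eps^2X^2e_\lambda^2$, which controls
$\mathcal C(z)$. The rest of the source is a sum of terms
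\[
\Pi_\lambda\cM\big(z_{\nu_0},\partial_x(u_{\nu_1}u_{\nu_2}z_{\nu_3})\big),\qquad
\nu_1\ge\nu_2,\quad\nu_1\ge\lambda/1000 .
\]
They vanish unless $\nu_1\gtrsim\max(\lambda,\nu_3)$. Those with all $\nu_j\in\cI_\lambda$
contribute $O(\eps X^2e_\lambda^2)$ in $L^1$, by \eqref{L2Linf}. By Lemma
\ref{le:sep}, any other term has $L^1$ norm at most a constant times
\begin{multline*}
X^2\lambda\big(\nu_2\min(\lambda,\nu_3)\big)^{\beta/2}e_\lambda e_{\nu_3}c_{\nu_1}c_{\nu_2}\\
\lesssim X^2e_\lambda^2\,(\nu_1^{1+\beta/2}c_{\nu_1})(\nu_2^{\beta/2}c_{\nu_2})
\min(\lambda/\nu_3,\nu_3/\lambda)^{\beta/4}.
\end{multline*}
The sum of these is $O(\eps^2X^2e_\lambda^2)$.

Put $Y=1+\eps X^2$. Integrating \eqref{basic} with $M=|z_\lambda^+|^2$ gives
$\|z_\lambda^+\|_{L^\infty L^2}^2\lesssim Ye_\lambda^2$. Hence the densities of $z$ satisfy
$[M,P]_\lambda\lesssim\|m\|_{C^k}Ye_\lambda^2$. Now apply Lemma \ref{le:int} with the symbol
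\eqref{rsep} to the pairs $(g,h)=(z,u)$, $(u,z)$ and $(z,z)$. Only $\mathcal J_4$ is
present. So \eqref{J4sep} and \eqref{ulaw} give, for $\lambda\perp\mu$,
\[
\|Z_\lambda U_\mu\|_{L^2}^2\lesssim Y\min(\lambda,\mu)^\beta e_\lambda^2c_\mu^2,\qquad
\|Z_\lambda Z_\mu\|_{L^2}^2\lesssim Y^2\min(\lambda,\mu)^\beta e_\lambda^2e_\mu^2 .
\]
Thus $X^2\lesssim1+\eps X^2$, and $X\lesssim1$. Since
$\|e\|_{\ell^2}\lesssim\|z(t_0)\|_{L^2}$, the proof is complete.
\end{proof}

\section{Proof of the main results}\label{s:end}

\subsection{Proof of Theorem \ref{th:main} (i) and (ii)}
The scaling \eqref{scaling}, with $\ell\in\theta^\Z$, multiplies the two norms in
\eqref{small} by $\ell^{-1/2}$ and $\ell^{1/2}$. All the assertions are scale invariant
and local in the data. So we may work in the open convex set
\[
\mathcal U=\{u_0\in H^s:\ \|u_0\|_{\dot B^{\beta/2}}+\|u_0\|_{\dot B^{1+\beta/2}}<3\bar\eps\}.
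\]
By \eqref{young}, condition \eqref{eps} holds on $\mathcal U$ with $\eps=C\bar\eps$.
Theorem \ref{th:env} therefore applies on $\mathcal U\cap H^\infty$.

Join two data of $\mathcal U\cap H^\infty$ by a segment. The derivative of the solution
along the segment solves the linearized equation. So Theorem \ref{th:lin} gives
\[
\|u(t)-u^*(t)\|_{L^2}\le Ce^{C|t|}\|u_0-u_0^*\|_{L^2}.
\]
If a sequence of such data converges in $H^s$ to a point of $\mathcal U$, the
solutions thus converge in $C([-T,T];L^2)$. By \eqref{young}, the sequences
$(\langle\lambda\rangle^sc_\lambda)_\lambda$ converge in $\ell^2$. Then \eqref{B1} makes the
high frequency tails uniformly small in $H^s$, and the solutions converge in
$C([-T,T];H^s)$. This gives the unique continuous extension. The limit solves the
equation because $H^s$ is an algebra. It conserves the $L^2$ norm, and it satisfies
\eqref{B1}-\eqref{B3} with $A=A_0$ by Fatou's lemma. For $s>3/2$, uniqueness follows
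from Gronwall's inequality for the $L^2$ norm of a difference. This proves (i).

The first bound in \eqref{bounds} follows from \eqref{B1} and \eqref{young}. For the
second, the Littlewood-Paley inequality gives
\[
\|u\|_{L^6}^6\lesssim\sum_{\lambda_1\le\lambda_2\le\lambda_3}
\|U_{\lambda_1}U_{\lambda_2}U_{\lambda_3}\|_{L^2}^2
\lesssim\sum_\lambda c_\lambda^4+\sum_{\lambda_1,\lambda_2,\lambda_3}
\lambda_2^{1+\beta}c_{\lambda_2}^2c_{\lambda_1}^2c_{\lambda_3}^2
\lesssim\|u_0\|_{L^2}^4 .
\]
Here we used \eqref{B3} and \eqref{p3} if $\lambda_1\perp\lambda_3$, and \eqref{B2}
otherwise. \qed

\subsection{Proof of Theorem \ref{th:main} (iii)}
The function $t\mapsto\|u_\lambda^+(t)\|_{L^6_x}^6$ is integrable and Lipschitz, so it tends
to $0$. Since $\sum\lambda^{1/2}c_\lambda<\infty$, Bernstein's inequality and dominated
convergence give $\|u(t)\|_{L^\infty}\to0$.

Fix $\lambda$, $m\in\cS$ and $\vartheta\in\R$; constants may now depend on these and on
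$u$. For large $\tau$ put $\zeta=\vartheta/\tau$ and
\[
m_t(\xi,\eta)=m(\xi,\eta)\exp\big(-\ii\zeta(\tau-t)\lambda^{-\beta}\delta(\xi,-\eta)\big),
\qquad0\le t\le\tau .
\]
The symbols $m_t$ and $\tau\partial_tm_t$ are bounded in $C^k$. Let $M^\sharp_t$ be the
corrected density of $u(t)$ with symbol $m_t$. We differentiate
$\int e^{\ii\zeta x}M_t^\sharp\,\diff x$ using \eqref{law}. The quadratic term coming from
$\partial_tm_t$ cancels the term $\ii\zeta P$. The functions $B$, $F$ and
$V_\lambda M^\sharp$ are $O(\|u(t)\|_{L^\infty}^2)$ in $L^1_x$. Hence, once
$|\zeta|\le\lambda/100$,
\[
\Big|\frac{\diff}{\diff t}\int e^{\ii\zeta x}M_t^\sharp\,\diff x\Big|
\lesssim\tau^{-1}\|u(t)\|_{L^\infty}^2+\mathcal R_\lambda(t).
\]
Integrate over $[T,\tau]$. As $\mathcal R_\lambda$ is integrable, we obtain
\begin{equation}\label{lim}
\lim_{T\to\infty}\limsup_{\tau\to\infty}\Big|\int e^{\ii\vartheta x/\tau}M(\tau,x)\,\diff x
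-\int\tilde m(\xi/\lambda)e^{-\ii\vartheta\omega'(\xi)}|\widehat u(T,\xi)|^2\,\diff\xi\Big|=0 .
\end{equation}

With $\vartheta=0$, this shows that $\int\tilde m(\xi/\lambda)|\widehat u(t,\xi)|^2\diff\xi$
converges. Every even function in $C_c^\infty(\R\setminus\{0\})$ is a finite sum of
functions $\tilde m(\cdot/\lambda)$. The measures $|\widehat u(t)|^2\diff\xi$ are even, and
by \eqref{B1} they are tight in $\R\setminus\{0\}$. This proves \eqref{as1}.

Next choose $m$ with $\tilde m=\psi(|\cdot|)$. By Plancherel's theorem,
$\int e^{\ii\zeta x}(M-uu_\lambda)\,\diff x\to0$ as $\zeta\to0$, uniformly in time. By
\eqref{B1}, $\sum_\lambda uu_\lambda$ converges to $u^2$ in $L^1_x$, uniformly in time.
Summing \eqref{lim} over $\lambda$ therefore gives \eqref{as2} for
$\Phi(y)=e^{\ii\vartheta y}$. L\'evy's continuity theorem gives the general case. \qed

\subsection{Proof of Theorem \ref{th:fail}}
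Let $\underline u$ be the global smooth solution with a small datum
$\underline u_0\in C_c^\infty$ such that $\|\underline u_0\|_{H^{s_0}}<\eps/2$ and
$a:=\underline u_0(0)\ne0$. Choose $\gamma$ with $\max(0,s_0-\frac12)<\gamma<\beta$, and
choose $0\ne g\in C_c^\infty$. For large $\lambda$, the datum
\[
u_0=\underline u_0+\lambda^{-\gamma}g(\lambda x)
\]
satisfies $\|u_0\|_{H^{s_0}}<\eps$ and $\|u_0\|_{\dot H^2}\sim\lambda^{3/2-\gamma}$. Constants
may now depend on $\underline u,g,C$. Suppose that for all large $\lambda$ the solution
$u$ exists on $[0,1]$ and satisfies $\|u(t)\|_{\dot H^2}\le C\|u_0\|_{\dot H^2}$ there.

Let $x_*'(t)=\underline u(t,x_*(t))^2$ with $x_*(0)=0$, and write
\[
u=\underline u+\lambda^{-\gamma}W(\tau,y),\qquad\tau=\lambda^{1-\gamma}t,\qquad
y=\lambda(x-x_*(t)).
\]
Then $W(0)=g$, $\|W(\tau)\|_{\dot H^2}\lesssim1$ for $0\le\tau\le\lambda^{1-\gamma}$, and
\[
\partial_\tau W+\partial_y\big(p\,W+\underline u\,W^2+\tfrac13\lambda^{-\gamma}W^3\big)
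=\lambda^{\gamma-\beta}|D|^\alpha\partial_yW,\qquad p=\lambda^\gamma(\underline u^2-x_*').
\]
Here $p(\tau,0)=0$, $|\partial_yp|\lesssim\lambda^{\gamma-1}$ and
$|\partial_y\underline u|\lesssim\lambda^{-1}$. Also $\underline u\to a$ locally uniformly in
$(\tau,y)$. We have
\[
\frac{\diff}{\diff\tau}\int W^2\,\diff y
=-\int\big(W^2\partial_yp+\tfrac23W^3\partial_y\underline u\big)\,\diff y,\qquad
\|W\|_{L^\infty}\lesssim\|W\|_{L^2}^{3/4}.
\]
So $W$ is bounded in $H^2$ on every bounded $\tau$-interval, uniformly in $\lambda$. By the
Arzel\`a-Ascoli theorem, a subsequence converges locally uniformly to a solution
$W\in L^\infty_{\mathrm{loc}}([0,\infty);H^2)$ of
\[
\partial_\tau W+2aW\partial_yW=0,\qquad W(0)=g .
\]
This is a global Lipschitz solution of Burgers' equation with a nonzero compactly
supported datum. That is impossible, because its characteristics cross. \qed

\section{Concluding remarks}

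Three questions remain open.

The first is the optimal exponent. Consider the infimum of those $s_0$ for which
smallness of a smooth datum in $H^{s_0}$ forces global existence with the bound
\eqref{bounds} for $\sigma=2$. Theorems \ref{th:main} and \ref{th:fail} place it in
$[\frac12-\alpha,\,1-\frac\alpha2]$. This interval has length $(1+\alpha)/2$ and excludes
the scaling exponent, but we do not determine the infimum. The proof of Theorem
\ref{th:fail} shows the difficulty: on a low frequency background, high frequencies
obey an equation with a \emph{quadratic} nonlinearity.

The second concerns the asymptotics. We do not know whether $\mathfrak m$ is always
absolutely continuous, or whether $|\widehat u(t)|$ converges in $L^2$. For the
integrable defocusing cubic Schr\"odinger equation, Chen \cite{Chen} shows that the
usual modified scattering formula can fail for unweighted data, while a generalized
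one holds. So one should not expect the formula of \cite{SW} to persist unchanged.

The third concerns the opposite sign of the nonlinearity. The sign is used only in
the proof of \eqref{L6}, where it is essential. Whether all small non-localized data
give global solutions for the other sign is not settled here.

\section{Appendix}

We prove the two algebraic lemmas used above. The first one locates the separated
frequencies.

\begin{lemma}\label{le:sep}
Let $m\in\cS$, and suppose that
$\Pi_\lambda\cM\big(g^0_{\nu_0},\partial_x(g^1_{\nu_1}g^2_{\nu_2}g^3_{\nu_3})\big)\ne0$ for some
real functions $g^j$. Then $\nu_0\in[0.7\lambda,1.4\lambda]$. Moreover, either all $\nu_j$
lie in $\cI_\lambda$, or the four frequencies form two separated pairs whose minima are
the two smallest $\nu_j$.
\end{lemma}

\begin{proof}
The first claim follows from the support of $m$. There are also $\xi_j$ with
$\nu_j/\theta\le|\xi_j|\le\theta\nu_j$ and $|\sum\xi_j|\le\lambda/50$. Order the $\nu_j$ as
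$\ell_1\le\ell_2\le\ell_3\le\ell_4$. If $\ell_1\perp\ell_3$ and $\ell_2\perp\ell_4$, we are done.
Otherwise three of the $\nu_j$ lie in an interval $[\nu,\theta^2\nu]$. The sum of the three
corresponding $\xi_j$ then has modulus in $[0.9\nu,3.1\nu]$, and the fourth $|\xi_j|$ is
within $\lambda/50$ of that modulus. Whether or not $\nu_0$ is among the three, it follows
that all $\nu_j$ lie in $[\lambda/10,10\lambda]$.
\end{proof}

The second one expresses the absence of nontrivial four-wave resonances. It is a
version of the division lemmas of \cite{IT1,IT4}.

\begin{lemma}\label{le:div}
Let $n\in C^\infty(\R^4)$ be symmetric and vanish when $\xi_1+\xi_2=\xi_3+\xi_4=0$. Then
there are symmetric functions $b,f$, supported in a fixed compact set and depending
linearly on $n$, such that \eqref{division} holds and
$\|b\|_{C^l}+\|f\|_{C^l}\le C_l\|n\|_{C^{l+3}}$ for all $l$. The last norm is taken on a
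fixed ball.
\end{lemma}

\begin{proof}
By a fixed partition of unity, followed by symmetrization, it suffices to construct
$b,f$ near a point of $(\R\setminus\{0\})^4$. If $\Sigma\ne0$ or $\Omega\ne0$ at that point, we
simply divide. If $\Sigma=0$ and three of the $\xi_j$ have the same sign, then
$\Omega\ne0$, because $\xi^{1-\beta}$ is strictly subadditive.

So we may assume $\Sigma=0$ and $\xi_1,\xi_3>0>\xi_2,\xi_4$. Use the linear coordinates
$(\xi_1,\xi_1+\xi_2,\xi_1+\xi_4,\Sigma)$. On $\Sigma=0$, identity \eqref{q} gives
\[
\Omega=(\xi_1+\xi_2)(\xi_1+\xi_4)\,q(|\xi_1|,\dots,|\xi_4|),\qquad q<0 .
\]
On the same hyperplane, $n$ vanishes when $\xi_1+\xi_2=0$ or $\xi_1+\xi_4=0$. By two
applications of Taylor's formula, $b=\ii n/\Omega$ is smooth on $\Sigma=0$. Extend $b$ so
that it does not depend on $\Sigma$. Then $n+\ii\Omega b$ vanishes on $\Sigma=0$, and
$f=\ii(n+\ii\Omega b)/\Sigma$ is smooth. Each of the three divisions costs one
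derivative.
\end{proof}

\end{document}
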